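\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\supp}{Supp}
\title{Smooth solutions of underdetermined nonlinear systems\\ by convex integration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract}

\medskip
Convex integration solves underdetermined nonlinear systems of order $r$ in the class $C^r$. We show that, on a compact manifold, it can be made to give $C^\infty$ solutions. For a generic system with more unknowns than equations, every noncharacteristic $C^r$ solution is a $C^r$ limit of smooth solutions. Under an explicit finite type condition, the relaxation theorem in one noncharacteristic direction and the $h$-principle for ample underdetermined elliptic systems both hold for smooth solutions. No right inverse of the linearized operator is assumed. We add infinitely many small oscillations, each of which cancels in advance the mean error of the next one.

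\section{Introduction}
\subsection{Notations and statement of the results}

Let $M$ be a compact smooth manifold, possibly with boundary. Let $E$ and $E'$ be real vector bundles over $M$, of ranks $q$ and $s\geq1$. Let $r\geq 1$ and let $\Omega$ be an open subset of the bundle $J^r$ of $r$-jets of sections of $E$. All bundles carry Euclidean metrics, and $x$ denotes the base point of a jet $z$. Let $\mathcal F$ be the Fr\'echet space of smooth fibre-preserving maps $F:\Omega\to E'$. We study the system
\begin{equation}\label{eq}
F(j^ru)=0\quad\text{on }M,
\end{equation}
without boundary conditions. Thus a solution is a section $u$ whose $r$-jet takes its values in
$$\cR_F:=\{z\in\Omega\mid F(z)=0\}.$$

For $\xi\in T^*_xM\setminus\{0\}$ and $v\in E_x$, let $\xi^r\otimes v$ be the $r$-jet at $x$ of $t^rv/r!$, where $t(x)=0$ and $dt(x)=\xi$. The affine spaces $z+\xi^r\otimes E_x$ are the \emph{principal subspaces}. Their intersections with a subset of $J^r$ are the \emph{slices} of that subset. The subset is \emph{ample} if the convex hull of every path component of every nonempty slice is the whole principal subspace. Writing $F'$ for the derivative along the fibres, the symbol of $F$ is
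$$\sigma_\xi(z):E_x\to E'_x,\qquad \sigma_\xi(z)v:=F'(z)(\xi^r\otimes v).$$
We say that $\xi$ is \emph{noncharacteristic at $z$} if $\sigma_\xi(z)$ is onto, and that $z$ is \emph{noncharacteristic} if such a $\xi$ exists. Our first result needs no other notion.

\begin{Theorem}\label{th-generic}
Assume that $q>s$. There is a residual subset of $\mathcal F$ such that, for every $F$ in this subset, every $C^r$ solution of \eqref{eq} whose jets are all noncharacteristic is the limit, in $C^r$, of a sequence of $C^\infty$ solutions of \eqref{eq}.
\end{Theorem}

To treat a given equation we use the following condition. If $z\in\cR_F$ and $\xi$ is noncharacteristic at $z$, then
$$S_{z,\xi}:=\{v\in E_x\mid z+\xi^r\otimes v\in\cR_F\}$$
is, near $0$, a submanifold of dimension $q-s$.

\begin{Definition}\label{def-type}
A point $z\in\cR_F$ is \emph{of finite type} if, for every nonzero linear form $\nu$ on $E'_x$, there is a covector $\xi$, noncharacteristic at $z$, such that the restriction of $\nu\circ\sigma_\xi(z)$ to $S_{z,\xi}$ does not vanish to infinite order at $0$.
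\end{Definition}

It is enough that, for one noncharacteristic $\xi$, no hyperplane of $E_x$ has contact of infinite order with $S_{z,\xi}$ at $0$. If $F$ is real analytic along the fibres, this means that the germ of $S_{z,\xi}$ is not contained in a hyperplane.

Let $\omega$ be a closed one-form without zeros. A smooth section $u_0$ is \emph{$\omega$-short} for a subset $\cR$ of $J^r$ if $\cR$ has a continuous section $\varphi$ with the following property. For every $x$, the point $\varphi(x)$ lies in $j^ru_0(x)+\omega(x)^r\otimes E_x$, and the convex hull of its path component in the corresponding slice of $\cR$ is a neighbourhood of $j^ru_0(x)$ in this principal subspace.

\begin{Theorem}\label{th-short}
Assume that every $z\in\cR_F$ is of finite type and that $\omega(x)$ is noncharacteristic at every such $z$. Then every section which is $\omega$-short for $\cR_F$ is a $C^{r-1}$ limit of $C^\infty$ solutions of \eqref{eq}.
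\end{Theorem}

\begin{Theorem}\label{th-h}
Assume that $\cR_F$ is ample, that every $z\in \cR_F$ is of finite type, and that every nonzero covector is noncharacteristic at every such $z$. Let $u_0$ be a smooth section of $E$ and let $\varphi$ be a continuous section of $\cR_F$ lying over $j^{r-1}u_0$. Then $u_0$ is a $C^{r-1}$ limit of $C^\infty$ solutions $u$ of \eqref{eq} such that $j^ru$ is homotopic to $\varphi$ among sections of $\cR_F$.
\end{Theorem}

All three theorems follow from the next one, which turns approximate $C^r$ solutions of a nearby system into exact smooth solutions of \eqref{eq}. Recall that a \emph{fine} neighbourhood of $F$ is defined by bounding finitely many derivatives of $\tilde F-F$ by a positive continuous function on $\Omega$.

\begin{Theorem}\label{th-main}
Assume that every point of $\cR_F$ is of finite type, and let $\delta:\Omega\to(0,\infty)$ be continuous. Every fine neighbourhood of $F$ contains a map $\tilde F$ for which $\cR_{\tilde F}$ has an open neighbourhood $U\subset\Omega$ with the following property. For every $C^r$ section $v$ with $j^rv(M)\subset U$, there is a $C^\infty$ solution $u$ of \eqref{eq} such that
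$$|j^ru-j^rv|<\delta(j^rv)\quad\text{on }M.$$
\end{Theorem}

\begin{Remark}\label{rem-CK}
Theorem~\ref{th-short} requires neither ellipticity nor hyperbolicity. Let $M$ be a torus or a closed ball, let $q\geq2$, and consider
\begin{equation}\label{CK}
\partial_1^ru=G+(a,a^3,\dots,a^{2q-1}).
\end{equation}
Here $G$ is an arbitrary smooth $\R^q$-valued function of $x$ and of the derivatives of $u$ of order at most $r$ other than $\partial_1^ru$, and $a$ is a free scalar function. Eliminating $a$ leaves $q-1$ equations. Their slices in the direction $dx_1$ are translates of a polynomial curve whose convex hull is $\R^q$. Hence every smooth map is $dx_1$-short, and smooth solutions of \eqref{CK} are dense in $C^{r-1}$. Without $a$, the system may have no local solution at all \cite{Lewy}.
\end{Remark}

\begin{Remark}
In Theorem~\ref{th-h}, the finite type condition follows from ampleness when $F$ is analytic along the fibres. As an example, let $g$ be a metric on $M$, let $h$ be a quadratic form of signature $(p,p)$ with $p\geq2\dim M$, and consider the equation $\operatorname{tr}_g(u^*h)=G(x,u)$ for immersions $u:M\to\R^{2p}$. A slice is a quadric $\{h=\text{const}\}$ minus a linear subspace of dimension $\dim M-1$. It is connected and its convex hull is $\R^{2p}$. A section $\varphi$ is given by $(\lambda\,df,\mu\,df)$, for an immersion $f:M\to\R^p$ and suitable positive functions $\lambda,\mu$. So smooth immersed solutions are $C^0$-dense, for every smooth $G$.
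\end{Remark}

\begin{Remark}
Genericity in Theorem~\ref{th-generic} cannot be replaced by the finite type condition, and one cannot take $\tilde F=F$ in Theorem~\ref{th-main}. On the two-torus, let $\alpha$ be a Liouville number and let $f$ be a smooth function such that $\partial_1w+\alpha\partial_2w=f$ has a $C^1$ solution but no smooth one. (Take for $w$ a lacunary Fourier series on the nearly resonant modes.) The system
$$\partial_1u^2=(\partial_1u^1)^2,\qquad \partial_1u^3+\alpha\partial_2u^3=f+(\partial_1u^1)^3$$
is of finite type at every point. Its first equation forces $\partial_1u^1=0$, so it has $C^1$ solutions and no smooth solution.

We do not treat noncompact manifolds, boundary value problems, or slices of infinite type. Systems without noncharacteristic covectors, such as the isometric immersion system in dimension at least two, are also outside our scope.
\end{Remark}

\subsection{Some earlier results}

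Convex integration was introduced by Gromov \cite{G73}, after the $C^1$ isometric embeddings of Nash \cite{N54} and Kuiper \cite{Kuiper}. For an open relation it gives smooth solutions, since a $C^r$ solution can be mollified. An equation is solved instead by a limit of corrugations which converges in $C^r$. In this way Gromov \cite[Section 2.4]{G86} and Spring \cite{S83}, \cite[Chapter 9]{S98} obtained $C^r$ solutions of underdetermined systems of order $r$, under convexity and non-flatness assumptions on the slices. These are the results closest to ours, and Theorems~\ref{th-short} and~\ref{th-h} are their $C^\infty$ counterparts. The regularity of solutions produced by convex integration is the subject of \cite{S91}; see \cite{G17} for a broad discussion of flexibility and smoothness. To our knowledge, it has remained open whether systems of this kind have $C^\infty$ solutions in general.

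Later versions of the method produce Lipschitz solutions of differential inclusions \cite{MS}, or gain H\"older regularity for particular equations \cite{Kallen,CDS,CHIL}. In all these works the solutions have finite regularity.

Smooth solutions are usually obtained from an implicit function theorem, as in \cite{N56} and \cite[Section 2.3]{G86}. This requires a right inverse of the linearized operator. Gromov proved that a generic underdetermined linear operator has a right inverse which is a differential operator \cite[Section 2.3.8]{G86}. The method is perturbative: the error of the approximate solution must be small in a high norm, compared with the size of the inverse. A $C^r$ solution, or its mollification, gives no such information.

Several techniques below are borrowed. Linearizing around a small nontrivial trajectory, to gain directions that are missing at rest, is Coron's return method \cite{C92}. Coron and Lissy \cite{CL} combined it with a local algebraic inversion, in order to replace source terms in all the equations of a system by one scalar control. Proposition~\ref{prop-step} uses that combination, for an averaged system and up to a small error. The resonance between $\cos\theta$ and $\cos m\theta$ is the one used by Murray and Sastry \cite{MuSa} to steer nonholonomic systems. Absorbing the errors of a corrugation by iterating on its amplitudes is due to K\"all\'en \cite{Kallen}, and smoothing at each step is due to Nash \cite{N56}. The category argument for Theorem~\ref{th-generic} is of the type introduced by Fort \cite{Fort}.

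\subsection{A model computation}

Suppose that a free function $a$ enters one equation through $a^{m+1}$, with $m\geq 1$. At $a=0$ it has no linear effect. Take instead
$$a=\rho\cos\theta+y(x)\cos m\theta,$$
where $\theta$ is a fast phase. The mean of $a^{m+1}$ has derivative $(m+1)2^{-m}\rho^m$ with respect to $y$ at $y=0$. So a slowly varying error can be cancelled by a pointwise choice of $y$, provided that it is smaller than a fixed power of $\rho$. The frequency needed for this is governed by the derivatives of the background, and not by $\rho$. We may therefore take $\rho$ to be a high negative power of the frequency, which makes the oscillation small in a high norm.

The difficulty is that the term $\rho\cos\theta$ creates its own mean error. This error is in general of size $\rho^2$, far more than $y$ can cancel. We deal with it one step earlier. At each step we solve, in place of \eqref{eq}, the equation obtained by averaging \eqref{eq} over the \emph{next} oscillation.

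\subsection{Plan of the article and outline of the proof}

\begin{itemize}
\item In Section~\ref{sec-osc}, we construct small periodic oscillations along the slices, depending on parameters $c$, on which $F$ has a constant value $\Phi_0(z,c)$. We compute the derivative of $\Phi_0$ in the parameters and we define $\tilde F$.
\item In Section~\ref{sec-av}, we extend this averaging to every order in a small parameter $\e$. This gives averaged operators $F_{k,\e}=F+O(\e^k)$. The main step, Proposition~\ref{prop-step}, turns an accurate solution for $F_{k,\e}$ into an accurate solution for $F_{k',\e^b}$. Here $k'\in\{k,k+1\}$ and $b$ is a fixed integer. The correction is small in a norm whose order tends to infinity with $k$.
\item In Section~\ref{sec-main}, we iterate this step and prove Theorem~\ref{th-main}.
\item In Section~\ref{sec-cons}, we deduce Theorems~\ref{th-generic}, \ref{th-short} and~\ref{th-h}.
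\end{itemize}

\section{Constructing suitable oscillations}\label{sec-osc}

In Sections~\ref{sec-osc}--\ref{sec-main}, every point of $\cR_F$ is of finite type.

\subsection{Choice of the directions}

We call \emph{direction} a quadruple $(t,m,\zeta,B)$, where $t\in C^\infty(M)$, $m\geq1$ is an integer, and $\zeta:\Omega\to E$ and $B:\Omega\to\operatorname{Hom}(E',E)$ are smooth, fibre-preserving, compactly supported maps such that
\begin{equation}\label{dir}
\sigma_{dt}(z)\zeta(z)=0\ \text{ on }\Omega,\qquad \sigma_{dt}(z)B(z)=\mathrm{Id}\ \text{ near }\supp\zeta.
\end{equation}
Here $\sigma_0:=0$ and $0^r\otimes v:=0$. For $z$ near $\supp\zeta$ and $(a,f)\in\R\times E'_x$ near $(0,F(z))$, let $\psi(z;a,f)\in E'_x$ be the small solution of
\begin{equation}\label{psi}
F\bigl(z+dt^r\otimes(a\zeta(z)+B(z)\psi)\bigr)=f.
\end{equation}
We attach to the direction the vector
$$V(z):=-\frac{1}{2^{m}m!}\,\partial_a^{m+1}\psi(z;0,F(z)).$$
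It vanishes where $\zeta$ does, so it extends by zero to a smooth map on $\Omega$.

\begin{Lemma}\label{lem-dir}
There is a sequence of directions $(t_j,m_j,\zeta_j,B_j)_{j\geq1}$ such that the family $(\supp B_j)$ is locally finite in $\Omega$ and the vectors $V_j(z)$ span $E'_x$ for every $z\in\cR_F$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem-dir}]
Let $z_0\in\cR_F$ and $\nu\neq0$, and let $\xi$ be given by Definition~\ref{def-type}. Let $B_0$ be a right inverse of $\sigma_\xi(z_0)$. Near $0$, the set $S_{z_0,\xi}$ is a graph $\{w+B_0\psi_0(w)\}$ over $\ker\sigma_\xi(z_0)$, with $\psi_0(w)=O(|w|^2)$. On this graph $\nu\circ\sigma_\xi(z_0)$ equals $\nu\psi_0(w)$. Hence there are $w$ and $m\geq1$ such that $\partial_a^{m+1}\nu\psi_0(aw)\neq0$ at $a=0$.

Extend $\xi$, $w$ and $B_0$ to $dt$, $\zeta$ and $B$ satisfying \eqref{dir}, with $\zeta$ and $B$ supported in a prescribed neighbourhood of $z_0$. Then $\nu V(z_0)\neq0$. Therefore finitely many such directions give vectors which span the fibre at $z_0$, and hence near $z_0$. Since $\cR_F$ is closed in $\Omega$, an exhaustion of $\Omega$ by compact sets gives a locally finite family. If this family is finite, we complete it with zero directions.
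\end{proof}

We fix such a sequence and write $\sigma_j:=\sigma_{dt_j}$.

\subsection{The averaged equation at leading order}

Let $\T$ be the product of countably many circles $\R/2\pi\mathbb Z$, with coordinates $\theta_j$. For $j\geq0$, let $A_j$ be the average with respect to all the $\theta_l$ with $l>j$. Put
$$\Pi_0:=A_0,\qquad \Pi_j:=A_j-A_{j-1}\quad(j\geq1).$$
Thus $\Pi_0$ is the mean. For $j\geq1$, the function $\Pi_jp$ depends only on $\theta_1,\dots,\theta_j$, has mean zero in $\theta_j$, and vanishes if $p$ is independent of $\theta_j$.

A \emph{control} is a sequence $c=(c_j,c_j')_{j\geq1}$ of pairs of complex numbers, and $|c|$ is its supremum norm. Near a given $z$, only finitely many entries will matter. For real $\rho$ and a real sequence $y$, we write $(\rho,y)$ for the control with $c_j=\rho$ and $c'_j=y_j$. The group $\T$ acts on controls by
$$\vartheta\cdot c:=(e^{\ii\vartheta_j}c_j,\,e^{\ii m_j\vartheta_j}c_j')_j .$$
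A function $f(z,c,\theta)$ is \emph{equivariant} if $f(z,\vartheta\cdot c,\theta)=f(z,c,\theta+\vartheta)$.

Given $p\in C^0(\T,E'_x)$, define
\begin{equation}\label{gj}
a_j:=\operatorname{Re}\bigl(c_je^{\ii\theta_j}+c'_je^{\ii m_j\theta_j}\bigr),\qquad g_j:=a_j\zeta_j(z)+B_j(z)\Pi_jp,
\end{equation}
and
$$Z_0:=z+\sum_j dt_j^r\otimes g_j.$$
Let $Q(z,w):=F(z+w)-F(z)-F'(z)w$, and consider the equation
\begin{equation}\label{cell}
p=-(1-\Pi_0)\,Q(z,Z_0-z).
\end{equation}
The remainder $Q$ vanishes to second order at $w=0$, and the sum defining $Z_0$ is locally finite. Hence there is a positive continuous function $\rho_0$ on $\Omega$ such that, for $|c|<\rho_0(z)$, the right-hand side of \eqref{cell} is a contraction of ratio $1/2$ of a small ball of $C^0(\T,E'_x)$ into its interior. The radius of this ball can be chosen continuous in $z$.

Let $p_0(z,c,\theta)$ be the fixed point, and let $Z_0(z,c,\theta)$ correspond to $p=p_0$. The function $p_0$ is smooth in $(z,c)$ with values in $C^0(\T)$. It is equivariant by uniqueness, and therefore it is also smooth in $\theta$. Moreover $p_0=0$ when $c=0$.

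\begin{Lemma}\label{lem-cell}
The value $\Phi_0(z,c):=F(Z_0(z,c,\theta))$ is independent of $\theta$. It is invariant under the action of $\T$ on $c$, and $\Phi_0(z,0)=F(z)$. Moreover, locally uniformly in $z$,
\begin{equation}\label{deriv}
\partial_{y_j}\Phi_0(z,(\rho,y))\big|_{y=0}=\rho^{m_j}\bigl(V_j(z)+O(\rho)\bigr).
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem-cell}]
If $z\notin\supp\zeta_j$, equation \eqref{cell} is invariant under translations in $\theta_j$. Then $p_0$ is independent of $\theta_j$, and $\Pi_jp_0=0$. With \eqref{dir}, this gives $\sigma_jB_j\Pi_jp_0=\Pi_jp_0$ for all $z$ and $j$. Hence $F'(z)(Z_0-z)=p_0$, and
$$F(Z_0)=F(z)+p_0+Q=F(z)+\Pi_0Q.$$
This proves the first assertions.

The Taylor series of $\Phi_0$ in $(c,\bar c)$ contains only invariant monomials. Consider an invariant monomial which is linear in $(c'_j,\bar c'_j)$ and otherwise contains only the variables $c_l,\bar c_l$. It is divisible by $\bar c_j^{\,m_j}$ or by $c_j^{m_j}$. So the left-hand side of \eqref{deriv} is $O(\rho^{m_j})$, and the coefficient of $\rho^{m_j}$ can be computed with $c_l=c'_l=0$ for $l\neq j$. We may also assume that $z\in\supp\zeta_j$, since otherwise both sides vanish.

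In this situation $p_0$ depends only on $\theta_j$. Dropping the index $j$, we get from \eqref{psi}
$$p_0=\psi(z;\rho\cos\theta+y\cos m\theta,\Phi_0).$$
The mean of $p_0$ is zero. Differentiating this relation at $y=0$ gives
$$\Pi_0\bigl[\partial_a\psi(z;\rho\cos\theta,\Phi_0)\cos m\theta\bigr]+(\mathrm{Id}+O(\rho))\,\partial_y\Phi_0=0.$$
The mean of $\cos^i\theta\cos m\theta$ is $0$ for $i<m$, and is $2^{-m}$ for $i=m$. Since $\Phi_0=F(z)+O(\rho)$, the first term equals $-\rho^mV(z)+O(\rho^{m+1})$. This proves \eqref{deriv}.
\end{proof}

\subsection{The nearby system}

\begin{Lemma}\label{lem-tilde}
Let $\delta$ and a fine neighbourhood of $F$ be given. There are a map $\tilde F$ in this neighbourhood, an open set $U\supset\cR_{\tilde F}$ and a smooth control $c^*(z)=(\rho_1(z),\beta(z))$ on $U$, with $|c^*|<\rho_0$, such that for $z\in U$
\begin{equation}\label{cstar}
\Phi_0(z,c^*(z))=0,\qquad \partial_y\Phi_0(z,c^*(z))\text{ is onto},\qquad |Z_0(z,c^*(z),\cdot)-z|<\delta(z)/2.
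\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem-tilde}]
Let $\Omega'$ be a closed neighbourhood of $\cR_F$ in $\Omega$ on which the $V_j$ span $E'$. Put
$$\tilde F(z):=\Phi_0(z,(\rho_1(z),0)),$$
where $\rho_1$ is a positive smooth function which is small in the fine topology. Such functions are obtained as $\sum\eta_i\chi_i$, with $(\chi_i)$ a locally finite partition of unity with compact supports and $\eta_i>0$ small.

If $\rho_1$ is small enough, then $\tilde F$ lies in the given neighbourhood, $\cR_{\tilde F}\subset\Omega'$, and $|Z_0(z,(\rho_1(z),0),\cdot)-z|<\delta(z)/2$. By \eqref{deriv}, we can also ensure that $A(z):=\partial_y\Phi_0(z,(\rho_1(z),0))$ is onto for $z\in\Omega'$.

The implicit function theorem gives, on a neighbourhood $U$ of $\cR_{\tilde F}$, a smooth map $f(z)\in E'_x$ which vanishes on $\cR_{\tilde F}$ and solves
$$\Phi_0\bigl(z,(\rho_1(z),A(z)^*f(z))\bigr)=0.$$
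We take $\beta:=A^*f$ and shrink $U$.
\end{proof}

\section{A solvability result on the averaged system}\label{sec-av}

\subsection{Definitions and notations}

We fix an open set $\Omega_0$ with compact closure in $\Omega$, and an integer $N\geq1$ such that $B_j=0$ on $\Omega_0$ for $j>N$. From now on $\theta\in\T^N$ and $c\in\C^{2N}$. We set
\begin{equation}\label{defb}
\ell:=\max_{j\leq N}m_j,\qquad b:=2N+2\ell+3,
\end{equation}
and
$$\mathcal D:=\{(z,c)\mid z\in\Omega_0,\ |c|<\rho_0(z),\ Z_0(z,c,\T^N)\subset\Omega_0\}.$$
The set $\mathcal D$ is open and invariant, and it contains $\Omega_0\times\{0\}$.

Choose connections on the bundles, and finitely many vector fields $X$ spanning $TM$. For a word $\alpha$ in these fields, $(\e\nabla)^\alpha$ is the corresponding product of the operators $\e\nabla_X$. For sections over $M$ depending on a small parameter $\e>0$, we write
$$f=O(\e^\kappa)\quad\text{if}\quad \e^i\|f\|_{C^i}\leq C_i\e^\kappa\ \text{ for every }i\geq0.$$
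These bounds behave in the usual way under products and under $\e\nabla_X$. The class $O(1)$ is stable under composition with a fixed smooth map, as long as the values stay in a compact subset of its domain.

For a function $f(x,\theta)$, put
$$f^\flat(x):=f\bigl(x,\e^{-2}t_1(x),\dots,\e^{-N-1}t_N(x)\bigr).$$
Then $\nabla_X(f^\flat)=(D_Xf)^\flat$, where
\begin{equation}\label{D}
D_X:=\e^{-1}(\e\nabla_X)+\sum_{j=1}^N\e^{-j-1}(Xt_j)\,\partial_{\theta_j}.
\end{equation}
Let $g$ be $E$-valued, depend only on $(x,\theta_1,\dots,\theta_j)$, and have mean zero in $\theta_j$. Let $\partial_{\theta_j}^{-1}$ denote the primitive with mean zero. On functions of these variables, $\e^{j+1}D_X$ equals $(Xt_j)\partial_{\theta_j}$ plus a multiple of $\e$. The map $j^r$ is a linear differential operator of order $r$, with symbol $v\mapsto\xi^r\otimes v$. Therefore
\begin{equation}\label{jet}
j^r\Bigl(\e^{(j+1)r}(\partial_{\theta_j}^{-r}g)^\flat\Bigr)=\bigl(dt_j^r\otimes g+\e P_jg\bigr)^\flat.
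\end{equation}
Here $P_j$ is a polynomial in $\e$, the $\e\nabla_X$, the $\partial_{\theta_l}$ and $\partial_{\theta_j}^{-1}$, whose coefficients are smooth functions of $x$ alone.

\begin{Definition}
An \emph{expression} is a smooth function, with values in the fibre over $x$ of a vector bundle, of $(z,c)\in\mathcal D$, of $\theta\in\T^N$, and of finitely many further variables $z_\alpha\in J^r_x$ and $c_\alpha\in\C^{2N}$ indexed by nonempty words. It is evaluated on a section $z$ and a function $c:M\to\C^{2N}$ by substituting
$$z_\alpha=(\e\nabla)^\alpha z,\qquad c_\alpha=(\e\nabla)^\alpha c.$$
We call $c$ and the $c_\alpha$ the \emph{control variables}. The torus acts on each of them in the same way, and equivariance refers to this simultaneous action.
\end{Definition}

By the chain rule, $\e\nabla_X$ sends an expression to $f_0+\e f_1$, where $f_0$ and $f_1$ are expressions. The second term comes from the horizontal derivative. Thus $\e\nabla_X$, $\Pi_j$, $P_j$ and, by \eqref{D}, $\e^bD_X$ all act on formal series in $\e$ whose coefficients are expressions. They preserve equivariance. We shall use the following observation:
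\begin{equation}\label{vanish}
\begin{gathered}
\text{an equivariant expression with mean zero in $\theta$}\\
\text{vanishes when all the control variables vanish.}
\end{gathered}
\end{equation}
Indeed, at such a point it is independent of $\theta$.

\subsection{Averaging to every order}

Let $\cE$ be either the operator $\cE[Z]=F(Z)$, or an operator
\begin{equation}\label{E}
\cE[Z]=F(Z)+\e^{bk}\,G\bigl(Z,((\e^bD)^\alpha Z)_\alpha,\e\bigr).
\end{equation}
In \eqref{E}, $k\geq1$, finitely many words occur, and $G$ is a smooth fibre-preserving map defined near $\{Z\in\Omega_0,\ \e=0\}$. Given a formal series $p=\sum\e^ip_i$, define $g_j$ by \eqref{gj} and put
\begin{equation}\label{Z}
Z:=z+\sum_{j=1}^N\bigl(dt_j^r\otimes g_j+\e P_jg_j\bigr).
\end{equation}

\begin{Proposition}\label{prop-av}
There are equivariant expressions $p_i$ with mean zero, $p_0$ being the solution of \eqref{cell}, such that
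$$\cE[Z]=\sum_{i\geq0}\e^i\Psi_i,$$
where the $\Psi_i$ are invariant expressions independent of $\theta$, and $\Psi_0=\Phi_0$. Write $\Phi_i$ for the coefficients obtained when $\cE=F$. Then:
\begin{enumerate}
\item for $i\geq1$, $\Phi_i$ vanishes when all the control variables vanish;
\item for the operator \eqref{E}, $\Psi_i=\Phi_i$ for $i<bk$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Proposition~\ref{prop-av}]
We solve, order by order,
\begin{equation}\label{formal}
p+(1-\Pi_0)\Bigl(\cE[Z]-\sum_j\sigma_j(z)B_j(z)\Pi_jp\Bigr)=0.
\end{equation}
At order $0$, this is \eqref{cell}. At order $i\geq1$, it reads
$$(\mathrm{Id}-\mathcal K)p_i=f_i,\qquad \mathcal Kp:=-(1-\Pi_0)\bigl(F'(Z_0)-F'(z)\bigr)\sum_jdt_j^r\otimes B_j\Pi_jp.$$
The right-hand side $f_i$ is an equivariant expression with mean zero, built from $p_0,\dots,p_{i-1}$. The operator $\mathcal K$ is the derivative at $p_0$ of the contraction in \eqref{cell}, so its norm on $C^0(\T^N)$ is at most $1/2$. Hence $p_i$ exists, is unique, has mean zero, and is smooth in the variables other than $\theta$, with values in $C^0(\T^N)$. It is equivariant by uniqueness, and so it is smooth in $\theta$ too.

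Consider the open set where $z\notin\supp\zeta_j$. There $Z_0$ is independent of $\theta_j$, so $\mathcal K$ commutes with translations in $\theta_j$. If $p_0,\dots,p_{i-1}$ are independent of $\theta_j$ on this set, then so is $f_i$, because all the operations involved are local in $z$. Hence $p_i$ is independent of $\theta_j$ there as well. By induction and \eqref{dir}, $\sigma_jB_j\Pi_jp=\Pi_jp$ everywhere. Equation \eqref{formal} then reduces to $(1-\Pi_0)\cE[Z]=0$.

The coefficients of $Z-z$ have mean zero, so the first property follows from \eqref{vanish}. The second one holds because the recursions for $F$ and for \eqref{E} coincide below the order $bk$.
\end{proof}

We can now define the averaged operators. For $k\geq1$ and a section $z$ of $\Omega_0$, let
\begin{equation}\label{Fk}
F_{k,\e}[z]:=\sum_{i<bk}\e^i\,\Phi_i\bigl(z,(\e^k,0)\bigr),
\end{equation}
the expressions being evaluated on $z$ and on the constant control $(\e^k,0)$. This makes sense when $z$ takes its values in a given compact subset of $\Omega_0$ and $\e$ is small. By Lemma~\ref{lem-cell} and the first property in Proposition~\ref{prop-av},
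\begin{equation}\label{Fk2}
F_{k,\e}[z]=F(z)+\e^kG_k\bigl(z,((\e\nabla)^\alpha z)_\alpha,\e\bigr),
\end{equation}
with $G_k$ smooth up to $\e=0$. Replacing $\e$ by $\e^b$, we obtain
\begin{equation}\label{Ek}
F_{k,\e^b}[Z^\flat]=(\cE_k[Z])^\flat
\end{equation}
for an operator $\cE_k$ of the form \eqref{E}. Proposition~\ref{prop-av} therefore applies to $\cE_k$. We write $\Psi^{k,L}:=\sum_{i<L}\e^i\Psi_i$ for the resulting series, truncated at order $L\geq1$.

\begin{Lemma}\label{lem-real}
Fix $k,L\geq 1$, $\kappa\geq0$ and a compact subset of $\mathcal D$. Let $v$ be a smooth section of $E$, let $z=j^rv$, and let $c:M\to\C^{2N}$ be smooth. Assume that $(z,c)$ takes its values in the compact subset, and that
$$z=O(1),\qquad c=O(\e^\kappa),\qquad \Psi^{k,L}(z,c)=O(\e^L).$$
Then, for $\e$ small, there is a smooth section $u'$ such that
\begin{gather}
\bigl|F_{k,\e^b}[j^ru']\bigr|\leq C\e^L,\label{r1}\\
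\bigl|j^ru'-Z_0(z,c,\cdot)^\flat\bigr|\leq C\e,\label{r2}\\
\|j^ru'-z\|_{C^i}\leq C_i\,\e^{\kappa-(N+1)i}\quad\text{for every }i\geq0.\label{r3}
\end{gather}
The constants and the threshold for $\e$ depend only on the fixed data and on the constants in the assumptions.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem-real}]
Take the series $p$ associated with $\cE_k$ and keep its terms of order less than $L$. Define $g_j$ and $Z$ from this finite sum by \eqref{gj} and \eqref{Z}, evaluate them on $(z,c)$, and put
$$u':=v+\sum_{j=1}^N\e^{(j+1)r}(\partial_{\theta_j}^{-r}g_j)^\flat.$$
By \eqref{jet}, $j^ru'=Z^\flat$. The variables $z_\alpha$ and $c_\alpha$ stay bounded, and $Z$ is a polynomial in $\e$ with constant term $Z_0$. This gives \eqref{r2}, and shows that $Z$ stays in a compact subset of $\Omega_0$.

The difference $\cE_k[Z]-\Psi^{k,L}$ is a smooth function of $\e$ and of the variables, whose Taylor series in $\e$ begins at order $L$. With \eqref{Ek}, this gives \eqref{r1}.

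Finally, by \eqref{vanish}, $Z-z$ and all its $\theta$-derivatives are $O(\e^\kappa)$, uniformly in $\theta$. By \eqref{D}, each derivative of $(Z-z)^\flat$ costs at most a factor $\e^{-N-1}$. This gives \eqref{r3}.
\end{proof}

\subsection{Algebraic solvability of the averaged system}

It remains to choose $c$ so that $\Psi^{k,L}(z,c)$ is very small. The derivatives of $c$ enter $\Psi^{k,L}$ only with a factor $\e$. So only a linear algebraic system has to be inverted, as the next lemma shows.

\begin{Lemma}\label{lem-chord}
Let $w=O(1)$ be a section with values in a compact subset $\mathcal W$ of a vector bundle over $M$. For $y:M\to\R^N$, put
$$H(y):=H_0(w,y)+\e H_1\bigl(w,y,((\e\nabla)^\alpha y)_\alpha,\e\bigr).$$
Here finitely many words occur, and $H_0$, $H_1$ are fixed smooth fibre-preserving maps with values in $E'$, defined near the set where $w\in\mathcal W$ and the other arguments vanish. Assume that $\partial_yH_0(\cdot,0)$ is onto on $\mathcal W$ and that $H(0)=O(\e)$. Then, for every $L\geq1$ and every small $\e$, there is $y=O(\e)$ such that $H(y)=O(\e^L)$.
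\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem-chord}]
The right inverse $A$ of least norm of $\partial_yH_0(w,0)$ is $O(1)$. Define
$$y^{(1)}:=0,\qquad y^{(i+1)}:=y^{(i)}-AH(y^{(i)}).$$
Assume that $y^{(i)}=O(\e)$ and $H(y^{(i)})=O(\e^i)$. Then $y^{(i+1)}-y^{(i)}=O(\e^i)$. On the segment joining these two functions, the differential of $H$ is $\partial_yH_0(w,0)$ plus a polynomial in the $\e\nabla_X$ with coefficients $O(\e)$. Hence $H(y^{(i+1)})=O(\e^{i+1})$. We take $y=y^{(L)}$.
\end{proof}

Fix integers $d_k\geq4bk$ which bound the lengths of the words occurring in \eqref{Fk}.

\begin{Definition}
Let $u$ be a smooth section with $j^ru(M)\subset\Omega_0$. The pair $(u,\e)$ is \emph{$k$-admissible} if
\begin{equation}\label{adm}
\|j^ru\|_{C^{d_k}}\leq\e^{-d_k/2}\qquad\text{and}\qquad \sup_M\bigl|F_{k,\e}[j^ru]\bigr|\leq\e^{2bk}.
\end{equation}
\end{Definition}

\begin{Proposition}\label{prop-step}
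Let $K_1\subset\Omega_0$ be a compact set on which $V_1,\dots,V_N$ span $E'$. For every $k\geq1$ there is $\bar\e_k\in(0,1)$ with the following property. Let $\e\leq\bar\e_k$, let $(u,\e)$ be $k$-admissible with $j^ru(M)\subset K_1$, and let $k'\in\{k,k+1\}$. Then there is a smooth section $u'$ such that $(u',\e^b)$ is $k'$-admissible and
\begin{gather}
\|j^ru'-j^ru\|_{C^i}\leq\e^{1/2}\quad\text{whenever }(N+1)i\leq k-1,\label{s1}\\
\sup_M|F(j^ru')|\leq\e^{1/2}.\label{s2}
\end{gather}
\end{Proposition}

\begin{proof}[Proof of Proposition~\ref{prop-step}]
All the constants in this proof may depend on $k$, but not on $u$ or $\e$. Let $K_2\subset\Omega_0$ be a compact neighbourhood of $K_1$ on which the $V_j$ still span.

\emph{Step 1: smoothing.} We smooth $u$ at the scale $\e$. To do so, we extend it across the boundary and convolve it in charts with a kernel whose moments of orders $1,\dots,d_k$ vanish. (For smoothing operators and interpolation inequalities, see \cite[Part II]{Hamilton}.) This gives a section $v$ such that $z:=j^rv$ satisfies $z=O(1)$ and
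\begin{equation}\label{moll}
\e^i\|z-j^ru\|_{C^i}\leq C\e^{d_k}\|j^ru\|_{C^{d_k}}\leq C\e^{2bk}\quad\text{for }0\leq i\leq d_k.
\end{equation}
For small $\e$, the segment from $j^ru$ to $z$ lies in $K_2$. By \eqref{adm} and \eqref{moll}, the section $f:=F_{k,\e}[z]$ satisfies $\sup|f|\leq C\e^{2bk}$. Also $f=O(1)$, since $z=O(1)$. The inequality $\|f\|_{C^i}^2\leq C\|f\|_{C^0}\|f\|_{C^{2i}}$ then yields
\begin{equation}\label{err}
F_{k,\e}[z]=O(\e^{bk}).
\end{equation}

\emph{Step 2: the error to be cancelled.} Put $\rho:=\e^k$ and $L:=2b^2k'+1$. Let $\Psi_i$ be the coefficients associated with $\cE_{k'}$. They equal $\Phi_i$ for $i<bk$. By \eqref{Fk} and \eqref{err}, $\Psi^{k',L}(z,(\rho,0))=O(\e^{bk})$. Since $b\geq2\ell+2$,
\begin{equation}\label{h}
h:=\rho^{-2\ell-1}\,\Psi^{k',L}(z,(\rho,0))=O(\e).
\end{equation}

\emph{Step 3: choice of the control.} For $y:M\to\R^N$, let
$$c(y):=\bigl(\rho,\,(\rho^{2\ell+1-m_j}y_j)_j\bigr).$$
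We expand $\Psi_i(z,c(y))$ around the constant control $(\rho,0)$, regarding $\rho$ as an independent variable for the moment.

Each $\Psi_i$ is invariant, so the argument on monomials in the proof of Lemma~\ref{lem-cell} applies to it. It shows that the derivative of $\Psi_i$ with respect to the real part of $c'_j$, or of $(c'_j)_\alpha$, taken at the constant control $(\rho,0)$, is $\rho^{m_j}$ times a smooth function. Hence the linear terms of the expansion are divisible by $\rho^{2\ell+1}$. For $i=0$ they equal, by \eqref{deriv},
$$\rho^{2\ell+1}\sum_jy_jV_j(z)$$
up to a smooth multiple of $\rho^{2\ell+2}$. Each increment $\rho^{2\ell+1-m_j}y_j$ is divisible by $\rho^{\ell+1}$, so the quadratic remainder is also a smooth multiple of $\rho^{2\ell+2}$.

The terms with $i\geq1$ carry a factor $\e$, and $\rho=\e^k$ is a multiple of $\e$. Consequently
$$\rho^{-2\ell-1}\,\Psi^{k',L}(z,c(y))=h+\sum_jy_jV_j(z)+\e H_1,$$
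where $H_1$ is a fixed smooth function of $z$, $y$, finitely many $z_\alpha$ and $(\e\nabla)^\alpha y$, and $\e$. By \eqref{h}, Lemma~\ref{lem-chord} applies with $w=(h,z,(z_\alpha))$. It gives $y=O(\e)$ such that
$$\Psi^{k',L}(z,c(y))=O(\e^L),\qquad c(y)=O(\e^k).$$

\emph{Step 4: the new section.} Let $u'$ be given by Lemma~\ref{lem-real}, applied with $k'$, $L$ and $\kappa=k$. For small $\e$, \eqref{r1} gives
$$|F_{k',\e^b}[j^ru']|\leq C\e^{2b^2k'+1}\leq(\e^b)^{2bk'}.$$
Since $b>2N+2$, \eqref{r3} gives
$$\|j^ru'\|_{C^{d_{k'}}}\leq C\e^{-(N+1)d_{k'}}\leq(\e^b)^{-d_{k'}/2}.$$
So $(u',\e^b)$ is $k'$-admissible.

If $(N+1)i\leq k-1$, then \eqref{r3} and \eqref{moll} give $\|j^ru'-j^ru\|_{C^i}\leq C\e$, which implies \eqref{s1}. Finally, $|F(z)|\leq C\e$ by \eqref{Fk2} and \eqref{err}, and $|j^ru'-z|\leq C\e$ by \eqref{r3}. This implies \eqref{s2}.
\end{proof}

\section{Proof of Theorem~\ref{th-main}}\label{sec-main}

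Let $\tilde F$, $U$ and $c^*$ be given by Lemma~\ref{lem-tilde}, and let $j^rv(M)\subset U$. By density of smooth sections, it suffices to treat a smooth $v$ and to obtain the bound $\frac34\delta(j^rv)$.

Put $z:=j^rv$. By \eqref{cstar} and Lemma~\ref{lem-cell}, the compact set
$$K:=\{Z_0(z(x),c^*(z(x)),\theta)\mid x\in M,\ \theta\in\T\}$$
is contained in $\cR_F$. Choose a compact neighbourhood $K_1\subset\Omega$ of $K$ on which the $V_j$ span $E'$. We use Section~\ref{sec-av} with a set $\Omega_0$ containing $K_1\cup z(M)$. Then $(z,c^*(z))$ takes its values in $\mathcal D$.

We first construct an admissible pair. Let $L:=2b^2+1$ and
$$H(y):=\Psi^{1,L}\bigl(z,\,c^*(z)+(0,y)\bigr).$$
The sections $z$ and $c^*(z)$ do not depend on $\e$, and the leading term of $\Psi^{1,L}$ is $\Phi_0$. By \eqref{cstar}, Lemma~\ref{lem-chord} applies and gives $y=O(\e)$ with $H(y)=O(\e^L)$. Lemma~\ref{lem-real}, with $k=1$ and $\kappa=0$, then gives a smooth section $u_0$. As in Step 4 above, $(u_0,\e^b)$ is $1$-admissible for small $\e$. By \eqref{r2} and \eqref{cstar},
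\begin{equation}\label{start}
\operatorname{dist}(j^ru_0(x),K)\leq C\e,\qquad |j^ru_0-z|\leq\tfrac12\delta(z)+C\e.
\end{equation}

Take $\e$ so small that $\e^b\leq\bar\e_1$. Put $\e_0:=\e^b$ and $k_0:=1$, and define
$$\e_{n+1}:=\e_n^b,\qquad
k_{n+1}:=\begin{cases}k_n+1&\text{if }\e_{n+1}\leq\bar\e_{k_n+1},\\ k_n&\text{otherwise.}\end{cases}$$
Then $\e_n\leq\bar\e_{k_n}$ for every $n$. Since $\e_n\to0$, we have $k_n\to\infty$.

Proposition~\ref{prop-step} now gives, by induction, sections $u_n$ such that $(u_n,\e_n)$ is $k_n$-admissible. Indeed, by \eqref{s1} with $i=0$, the jet $j^ru_n$ stays within $\sum_l\e_l^{1/2}$ of $j^ru_0$. This sum tends to $0$ with $\e$. By \eqref{start}, we can therefore fix $\e$ so that $j^ru_n(M)\subset K_1$ at every step, and so that $C\e+\sum_l\e_l^{1/2}<\frac14\min_M\delta(z)$.

For each $i$, estimate \eqref{s1} applies to $u_{n+1}-u_n$ for all large $n$, because $k_n\to\infty$. Hence $(u_n)$ converges in $C^\infty$ to a section $u$. We have $j^ru(M)\subset K_1\subset\Omega$, and $F(j^ru)=0$ by \eqref{s2}. Finally, $|j^ru-z|<\frac34\delta(z)$. Theorem~\ref{th-main} is proved. \qed

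\section{Proofs of Theorems~\ref{th-generic}, \ref{th-short} and \ref{th-h}}\label{sec-cons}

\subsection{Generic systems}

\begin{Lemma}\label{lem-Thom}
If $q>s$, then for $F$ in a residual subset of $\mathcal F$, every noncharacteristic point of $\cR_F$ is of finite type.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem-Thom}]
We work in countably many local trivializations. Fix an integer $\mu>\dim\Omega+\dim M+s+1$, and consider the Taylor polynomial of degree $\mu$ of $F$ along the fibre at $z$. Let $W$ be the set of polynomials for which $F(z)=0$ and there are unit covectors $\xi,\nu$ such that $\sigma_\xi(z)$ is onto and $\nu\circ\sigma_\xi(z)$ has zero $\mu$-jet along $S_{z,\xi}$. This set is semialgebraic.

Fix $\xi$, $\nu$ and the linear part of the polynomial. Since $q>s$, there is a nonzero $w\in\ker\sigma_\xi(z)$. With the notation of the proof of Lemma~\ref{lem-dir}, the coefficient of $a^i$ in $\nu\psi_0(aw)$, for $2\leq i\leq\mu$, equals
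$$-\tfrac1{i!}\,\nu F^{(i)}(z)(\xi^r\otimes w,\dots,\xi^r\otimes w)$$
plus a function of the derivatives of lower order. The vanishing of these coefficients imposes $\mu-1$ independent conditions.

Letting $\xi$ and $\nu$ vary, we see that $W$ is a finite union of submanifolds of codimension at least $\mu-1-\dim M-s>\dim\Omega$. By Thom's transversality theorem, the Taylor polynomials of a generic $F$ avoid $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-generic}]
Fix a countable base of open balls $\mathcal B$ of the space of $C^r$ sections of $E$, with the norm $\sup|j^ru|$. Let $\mathcal A_{\mathcal B}$ be the closure in $\mathcal F$ of the set of maps $F$ for which \eqref{eq} has a solution in $\mathcal B$. The boundary of the closed set $\mathcal A_{\mathcal B}$ is nowhere dense. We remove all these boundaries from the residual set of Lemma~\ref{lem-Thom}, and we take $F$ in the remaining residual set.

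Let $u$ be a $C^r$ solution whose jets lie in the open set $\Omega_1\subset\Omega$ of noncharacteristic points, and let $\eta>0$. Choose a compact neighbourhood $K\subset\Omega_1$ of $j^ru(M)$. Choose a ball $\mathcal B\ni u$ of diameter less than $\eta$, whose elements have their jets in $K$. Since $F\in\mathcal A_{\mathcal B}$, the map $F$ is an interior point of $\mathcal A_{\mathcal B}$.

Let $\chi\in C^\infty_c(\Omega_1)$ equal $1$ on $K$. Apply Theorem~\ref{th-main} to the restriction of $F$ to $\Omega_1$, with $\delta=\eta$. We take $\tilde F$ so close to $F$ that $F+\chi(\tilde F-F)$ belongs to $\mathcal A_{\mathcal B}$. Then there are $F_n\in\mathcal F$ converging uniformly on $K$ to $\tilde F$, and $v_n\in\mathcal B$ with $F_n(j^rv_n)=0$. Thus $\tilde F(j^rv_n)\to0$ uniformly.

On the compact set $K\setminus U$, $|\tilde F|$ has a positive lower bound. Hence $j^rv_n(M)\subset U$ for large $n$. Theorem~\ref{th-main} gives a smooth solution of \eqref{eq} within $\eta$ of $v_n$, and so within $2\eta$ of $u$.
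\end{proof}

\subsection{Short sections and ample systems}

We use convex integration for open relations, in the following form; see \cite[Sections 2.4.2 and 2.4.3]{G86} and \cite{S98}.

\begin{Proposition}[Gromov]\label{prop-G}
Let $\mathcal U\subset J^r$ be open, let $u_0$ be a smooth section of $E$, and let $\varphi$ be a continuous section of $\mathcal U$ lying over $j^{r-1}u_0$. Assume either that $\varphi$ makes $u_0$ $\omega$-short for $\mathcal U$, or that $\mathcal U$ is ample. Then $u_0$ is a $C^{r-1}$ limit of smooth sections $v$ such that $j^rv$ is a section of $\mathcal U$, homotopic to $\varphi$ in $\mathcal U$.
\end{Proposition}

\begin{proof}[Proof of Theorems~\ref{th-short} and \ref{th-h}]
In the case of Theorem~\ref{th-short}, $\xi$ will denote $\omega(x)$. In the case of Theorem~\ref{th-h}, it ranges over all unit covectors. We shrink $\Omega$ around $\cR_F$ so that these $\xi$ are noncharacteristic at every point of $\Omega$. Since $F$ is then a submersion on the fibres, we may also assume that $\Omega$ retracts fibrewise onto $\cR_F$.

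Let $\Delta:\Omega\to(0,1]$ be continuous and at most equal to the distance, in the fibre, to the complement of $\Omega$. A curve in a fibre which satisfies $|\dot z|\leq\Delta(z)$ stays in a compact subset of $\Omega$ during any bounded time interval.

Put $F_\lambda:=F+\lambda(\tilde F-F)$ for $\lambda\in[0,1]$. For $\tilde F$ in a fixed fine neighbourhood of $F$, the restriction of $F_\lambda'(z)$ to $\xi^r\otimes E_x$ is onto. Its right inverse of least norm, $I_{\lambda,\xi}(z)$, is bounded by a positive continuous function $\Lambda(z)$ which does not depend on $\tilde F$, $\lambda$ or $\xi$. Let $\gamma\in(0,1)$ be small. We apply Theorem~\ref{th-main} with $\delta=\gamma\Delta$, and we require that $\Lambda|\tilde F-F|\leq\gamma\Delta$.

\emph{Step 1: the assumptions pass to $\tilde F$.} The flow of
\begin{equation}\label{flow}
\frac{dz}{d\lambda}=-I_{\lambda,\xi}(z)\,(\tilde F-F)(z),\qquad 0\leq\lambda\leq1,
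\end{equation}
exists in both time directions and keeps $F_\lambda(z)$ constant. It stays in a principal subspace and moves points by at most $\gamma$. So it maps each slice of $\cR_F$ homeomorphically onto the corresponding slice of $\cR_{\tilde F}$.

In the case of Theorem~\ref{th-h}, a convex set which comes within $\gamma$ of every point of an affine space is the whole space. Hence $\cR_{\tilde F}$ is ample. Now use, in \eqref{flow}, the right inverse of least norm of $F'_\lambda$ on the whole kernel of $J^r\to J^{r-1}$. This flow deforms $\varphi$, inside $\Omega$, into a section $\tilde\varphi$ of $\cR_{\tilde F}$ lying over $j^{r-1}u_0$.

In the case of Theorem~\ref{th-short}, paths in a slice can be deformed into the neighbouring slices, because $\sigma_\omega$ is onto. By compactness of $M$, the convex hulls in the definition of shortness therefore contain balls of a fixed radius $\gamma_0>0$ around the points $j^ru_0(x)$. Take $\gamma<\gamma_0$. The flow \eqref{flow} changes the support functions of these hulls by at most $\gamma$. So the image $\tilde\varphi$ of $\varphi$ makes $u_0$ $\omega$-short for $\cR_{\tilde F}$.

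\emph{Step 2: an open relation.} Let $\mathcal U:=\{z\in\Omega\mid|\tilde F(z)|<\eta(z)\}$. The positive smooth function $\eta$ is chosen so small, in the fine topology, that
$$\mathcal U\subset U,\qquad 2\Lambda\eta\leq\Delta,\qquad 2\Lambda|\eta'|\leq1.$$
In the case of Theorem~\ref{th-short}, $\tilde\varphi$ makes $u_0$ $\omega$-short for $\mathcal U$, since $\mathcal U\supset\cR_{\tilde F}$.

In the case of Theorem~\ref{th-h}, we check that $\mathcal U$ is ample. Start from $z_0\in\mathcal U$, put $f_0:=|\tilde F(z_0)|$, and follow $dz/d\lambda=-I_{1,\xi}(z)\tilde F(z)$ for $\lambda\geq0$. Along this curve,
$$|\tilde F(z)|=f_0e^{-\lambda},\qquad \eta(z)\geq\eta(z_0)-\tfrac12f_0(1-e^{-\lambda})>\tfrac12f_0(1+e^{-\lambda}).$$
So the curve stays in $\mathcal U$, and its speed is at most $2\Lambda\eta\, e^{-\lambda}\leq\Delta e^{-\lambda}$. It therefore converges to a point of $\cR_{\tilde F}$ in the same principal subspace. Thus every path component of a slice of $\mathcal U$ contains a path component of a slice of $\cR_{\tilde F}$, and $\mathcal U$ is ample.

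\emph{Step 3: conclusion.} In both cases, Proposition~\ref{prop-G} gives a smooth $v$, arbitrarily close to $u_0$ in $C^{r-1}$, with $j^rv$ homotopic to $\tilde\varphi$ in $\mathcal U\subset U$. Theorem~\ref{th-main} gives a smooth solution $u$ of \eqref{eq} with $|j^ru-j^rv|<\gamma\Delta(j^rv)$. Since $\gamma$ is arbitrarily small, this proves the approximation statements.

The segment from $j^ru$ to $j^rv$ lies in $\Omega$. Hence $j^ru$ is homotopic to $\varphi$ among sections of $\Omega$. Composing this homotopy with the retraction onto $\cR_F$ completes the proof.
\end{proof}

\end{document}
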